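\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathrsfs}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}\newcommand{\K}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\hf}{\mathscr F}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\newcommand{\flb}{{\bar{\mathfrak l}}}
\newcommand{\qq}{\mathsf q}\newcommand{\xx}{\mathsf x}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\As}{As}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
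\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Char}{Char}\DeclareMathOperator{\bal}{bal}

\begin{document}
\title[Non-triviality of Hirzebruch--Zagier classes]{Non-triviality of the anticyclotomic Euler system of Hirzebruch--Zagier cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Mazur's conjecture for the Euler system of Hirzebruch--Zagier cycles of Alonso--Castella--Rivero. Under a Heegner-type hypothesis, we determine exactly when its bottom class is non-torsion. We also show that almost all central values of the Asai $L$-function of a Hilbert modular form, twisted by Hecke characters of dominant weight in an anticyclotomic family, are nonzero. This removes the non-vanishing hypothesis from the known divisibility in the Iwasawa Main Conjecture, and gives the dimension of almost all Bloch--Kato Selmer groups in the family.
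\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Alonso, Castella and Rivero \cite{ACR25} built an anticyclotomic Euler system from Hirzebruch--Zagier cycles. Their arithmetic applications all assume that it does not vanish. In this paper we prove this non-vanishing. The result is the counterpart of the theorem of Cornut \cite{Cor} and Vatsal \cite{Vat} on Heegner points, and it rests on a non-vanishing theorem for central values of $L$-functions of degree eight.

\subsection{Setting}
Let $F$ be a real quadratic field of discriminant $d_F$, with non-trivial automorphism $\sigma$. Let $g$ be a Hilbert newform over $F$ of parallel weight $l\ge2$, conductor $\mathfrak N_g$ and nebentype $\chi_g$. Let $\K$ be an imaginary quadratic field of discriminant $-D$ and class number $h_\K$. Write $\varepsilon_F,\varepsilon_\K$ for the two quadratic characters.

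A Hecke character $\psi$ of $\K$ has \emph{weight $k$} if its infinity type is $(1-k,0)$. We call it \emph{self-dual} if the nebentype of its theta series $\theta_\psi$ is inverse to the restriction of $\chi_g$ to $\Q$. This forces $k$ to be even. Fix a self-dual $\psi$ of weight $k\ge2$ and conductor $\mathfrak c$, and put $N_\psi=D\,\Nm(\mathfrak c)$ and $N=N_\psi\Nm(\mathfrak N_g)$.

Call a prime $q$ \emph{admissible} if it splits in $F$ and some prime $\fq\mid q$ of $F$ satisfies $\fq\nmid\mathfrak N_g$ and $a_\fq(g)\ne0$. We use the following hypotheses.
\begin{itemize}
\item[(G)] The form $g$ is not of CM type, and $g^\sigma$ is not a twist of $g$.
\item[(H1)] Every prime dividing $2d_FN$ that does not split in $\K$ is admissible.
\item[(H2)] Every prime $q$ that splits in $\K$ and has $q\cO_\K\mid\mathfrak c$ is admissible.
\end{itemize}

\subsection{The Euler system}
Let $p\nmid 2d_FNh_\K$ be a prime split in $\K$, fix $\iota_p:\overline\Q\hookrightarrow\overline\Q_p$, and suppose that $g$ is ordinary at $p$. Let $\Lambda$ be the Iwasawa algebra of the anticyclotomic $\Z_p$-extension $\K[p^\infty]/\K$. The bottom class of the Euler system of \cite{ACR25} is
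\[
\kappa_{\psi,g,\infty}\in\Sel_{\bal}(\K[p^\infty],T),\qquad
T\subset V_\psi=\As(V_g)|_{G_\K}(\psi_{\mathfrak P}^{-1})(2-l-k/2).
\]
It depends on a tame level $M$ and on test vectors of that level. We allow $M$ to be any power of $d_FN$, which amounts to regarding $g$ as an oldform in the construction.

\begin{thmintro}[Theorem~\ref{thm:class} and Proposition~\ref{prop:zero}]\label{A}
\leavevmode
\begin{enumerate}
\item Assume {\rm(G), (H1), (H2)}. For a suitable level and suitable test vectors, $\kappa_{\psi,g,\infty}$ is not $\Lambda$-torsion.
\item If some prime dividing $N_\psi$ is inert in $F$ and prime to $\mathfrak N_g$, then $\kappa_{\psi,g,\infty}$ is $\Lambda$-torsion for all levels and test vectors.
\end{enumerate}
\end{thmintro}

The two parts combine into a criterion. Assume (G). Suppose that the primes dividing $2d_F\Nm(\mathfrak N_g)$ split in $\K$ and are prime to $\mathfrak c$, and that $a_\fq(g)\neq0$ for all $\fq\mid N_\psi$. Then \emph{some choice of $\kappa_{\psi,g,\infty}$ is non-torsion if and only if every prime dividing $N_\psi$ splits in $F$.}

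The analytic input needs no ordinarity assumption. We normalize $L$-functions to have centre $1/2$.

\begin{thmintro}[Theorem~\ref{thm:occur}]\label{B}
Assume {\rm(G)} and {\rm(H1)}, and let $\ell$ be any prime split in $\K$. Then
\[
L(1/2,\As(g)\otimes\theta_{\psi'})\ne0
\]
for all but finitely many self-dual $\psi'$ of weight at least $2l$ and conductor dividing $\mathfrak c\ell^\infty$.
\end{thmintro}

The weight and the conductor vary simultaneously here. Some condition like (G) is needed: if $g$ is a base change, the $L$-function has a Hecke $L$-function as a factor, and that factor can have sign $-1$.

\subsection{Applications}
We use the Selmer groups of \cite{ACR25}, and ``big image'' has the meaning given there. Let $X_{\iota_p}$ be the group of anticyclotomic Hecke characters whose $p$-adic avatar factors through $\mathrm{Gal}(\K[p^\infty]/\K)$.

\begin{thmintro}[Section~\ref{sec:app}]\label{C}
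In the setting of Theorem~\ref{A}(1), assume that $V_\psi$ has big image.
\begin{enumerate}
\item Both $\Sel_{\bal}(\K[p^\infty],T)$ and $X_{\bal}(\K[p^\infty],A)$ have $\Lambda$-rank one, and in $\Lambda[1/p]$
\[
\Char_\Lambda\bigl(X_{\bal}(\K[p^\infty],A)_{\rm tors}\bigr)\supset
\Char_\Lambda\bigl(\Sel_{\bal}(\K[p^\infty],T)/\Lambda\kappa_{\psi,g,\infty}\bigr)^2\neq0 .
\]
\item The unbalanced Selmer module $X_{\mathcal F}(\K[p^\infty],A)$ is $\Lambda$-torsion.
\item For all but finitely many $\psi'\in\psi X_{\iota_p}$ of weight $k'\ge2$, the following holds. If $k'<2l$, the Bloch--Kato Selmer group $\Sel(\K,V_{\psi'})$ is a line, spanned by the specialization of $\kappa_{\psi,g,\infty}$. If $k'\geq 2l$, then
\[
\dim\Sel(\K,V_{\psi'})=0=\mathrm{ord}_{s=1/2}L(s,\As(g)\otimes\theta_{\psi'}).
\]
\end{enumerate}
\end{thmintro}

Theorem~\ref{C} uses \cite[Thm.~C]{ACR25}, and through it the Euler system machinery of \cite{JNS}. Theorems~\ref{A} and \ref{B} do not.

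\subsection{Outline of the proof}
Under (H1), the binary theta series of $\K$ are diagonal restrictions of unary theta series over $F$. A sum of twisted triple product periods is therefore the integral over $\SL_2/\Q$ of a function on the metaplectic cover of $\SL_2/F$. In Section~\ref{sec:seed} we show that the \emph{continuous} spectrum of this function contributes non-trivially. This gives one nonzero period, for a character with prescribed components at the non-split primes and no control elsewhere.

In Section~\ref{sec:prop} we recover that control by using $\ell$-adic families for \emph{all} split primes $\ell$. Together they connect any two characters with the same non-split components.

In Section~\ref{sec:class} we pass from periods to cohomology classes. We write an \'etale class on the Hilbert modular surface as a sum of symbols in $K_2$, restrict it to the cycles, and differentiate with respect to a $p$-power root of unity.

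\subsection{Further directions}
We do not prove equality in Theorem~\ref{C}(1), nor the non-vanishing of central derivatives when $k'<2l$. Hypothesis (H1) implies that the quaternion algebra $(d_F,-D)$ is split, and our method says nothing about periods over the split group when it is not.

\subsection{Related works}
Whether the Cornut--Vatsal theorem extends to Euler systems of this kind was asked in the introduction of \cite{ACR21}. The models for Theorem~\ref{B} are the theorems of Greenberg \cite{Gre} and Rohrlich \cite{Roh} on Hecke $L$-functions. The closest result we know in degree four over $\K$ is that of Jiang--Zhang \cite{JZ}. For a generic parameter of $\mathrm U(2,2)$ they obtain one non-vanishing twist, with no control of its ramification.

Expanding one period in two ways is the principle of \cite{Rez}; a related identity with the classical theta function is due to Bir\'o \cite{Bir}. Our Eisenstein term combines Shimura's symmetric square integral \cite{Shi} with a metaplectic version of the intertwining periods of \cite{JLR}. Spreading non-vanishing along a single $p$-adic family is a familiar device; see for instance \cite{Eis}.

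Twisted triple product $p$-adic $L$-functions were constructed in \cite{BF,Ish}, and related to syntomic Abel--Jacobi images in \cite{BF,FJ,HK}. We do not use those formulae. The differentiation of symbols in Section~\ref{sec:class} is borrowed from Kato's explicit reciprocity law, as presented in \cite{Sch}.

\section{Review of twisted triple product periods}

\subsection{General notations}
Put $\delta=\sqrt{d_F}$ and $F_v=F\otimes\Q_v$. For $\nu$ in $F$ or $F_v$, put $n(\nu)=\tr\nu$ and $m(\nu)=\tr(\delta\nu)$. Write $d(y)=\mathrm{diag}(y,1)$ and $t(a)=\mathrm{diag}(a,a^{-1})$, and let $B\supset U$ be the upper triangular subgroup and its unipotent radical. Kirillov models over $F$ refer to the standard additive character composed with the trace. From now on a place of $\Q$ is called \emph{split} or \emph{non-split} according to its behaviour in $\K$.

We normalize Hecke characters to be unitary, so $\psi_\infty(z)=(z/|z|)^{1-k}$. Let $\Theta_\psi$ be the automorphic induction of $\psi$ to $\GL_2(\A)$. Let $\pi$ be the unitary automorphic representation attached to the complex conjugate of $g$. It is tempered \cite{Bla}. Self-duality says that the central characters of $\pi$ and $\Theta_\psi$ agree on $\A^\times$. We adelize using the groups $V_1(M)$ of matrices with bottom row $\equiv(0,1)$ modulo $M$. The other usual convention replaces $(g,\theta_\psi)$ by the complex conjugate pair, which affects none of our hypotheses.

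A vector $\phi\in\pi_f$ with Kirillov function $W_\phi$ gives a holomorphic Hilbert cuspform $g_\phi$. At the point $(\tau+u\delta,\tau-u\delta)$ its expansion is
\[
g_\phi(\qq,\xx)=\sum_{n,m}a(n,m)\qq^n\xx^m=\sum_{\nu\gg0}\Nm(\nu)^{l/2}W_\phi(\nu)\,\qq^{n(\nu)}\xx^{m(\nu)},
\qquad \qq=e^{2\pi i\tau},\ \xx=e^{2\pi iu}.
\]
The vectors with algebraic $W_\phi$ span $\pi_f$. For these, the $a(n,m)$ lie in a number field and have bounded denominators.

\subsection{Periods}
Let $\pi_\infty^+\subset\pi_\infty$ be the module generated by the holomorphic vector under the Lie algebra, and put $\pi^+=\pi_\infty^+\otimes\pi_f$. Let $\pr_\psi:\pi^+\to\Theta_\psi$ be restriction to $\GL_2(\A)$ followed by orthogonal projection.

\begin{defn}
A self-dual character $\psi$ of weight $\geq2$ \emph{occurs} if $\pr_\psi\ne0$.
\end{defn}

Ichino's formula \cite{Ich} expresses the squared absolute value of such a period as the central $L$-value times convergent local integrals. Hence
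\begin{equation}\label{eq:ichino}
\psi\text{ occurs}\quad\Longrightarrow\quad L(1/2,\As(g)\otimes\theta_\psi)\neq0 .
\end{equation}
Under the diagonal $\mathfrak{sl}_2$, the module $\pi^+_\infty$ is the direct sum of the lowest weight modules of weights $2l+2j$, $j\ge0$. Let $v_j$ be their lowest weight vectors. Then $\psi$ occurs if and only if $k=2l+2j$ with $j\geq0$ and $\pr_\psi(v_j\otimes\pi_f)\ne0$. The restriction of $v_j\otimes\phi$ corresponds to the Rankin--Cohen bracket
\begin{equation}\label{eq:RC}
[g_\phi]_j=\sum_{n,m}a(n,m)Q_j(n,m)\qq^n .
\end{equation}
Here $Q_j$ is a polynomial that we may normalize by $Q_j(0,m)=m^j$, since the usual bracket polynomial takes the value $\pm\binom{2l+2j-2}{j}$ at $(\nu,\nu^\sigma)=(1,-1)$.

\subsection{Test vectors}

\begin{lemma}\label{lem:split}
Let $\ell=\fl\flb$ be split, and let $\lambda:\pi_\ell\to\Theta_{\psi,\ell}=\Ind(\psi_\flb,\psi_\fl)$ be a nonzero $\GL_2(\Q_\ell)$-map. There is $C\ne0$ such that
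\[
\lambda(W)(1)=C\int_{\Q_\ell^\times}W(y/2\delta)\,\psi_\flb(y)^{-1}|y|^{-1/2}\,d^\times y
\qquad\text{for all }W\in C_c^\infty(F_\ell^\times)\subset\pi_\ell .
\]
\end{lemma}
\begin{proof}
The functional $W\mapsto\lambda(W)(1)$ on $\pi_\ell$ is nonzero and $U(\Q_\ell)$-invariant, and $d(y)$ acts on it by $\psi_\flb(y)|y|^{1/2}$. Taking $U(\Q_\ell)$-coinvariants of $C_c^\infty(F_\ell^\times)$ is restriction to the line of trace zero. This gives the formula for some $C$. If $C=0$, the functional factors through the Jacquet module of $\pi_\ell$. By temperedness, the eigencharacters of $d(y)$ there have absolute value $|y|^a$ with $a\ge1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:test}
Assume {\rm(H1)} and {\rm(H2)} at the prime $q$. A nonzero $\GL_2(\Q_q)$-map $\pi_q\to\Theta_{\psi,q}$ is nonzero on the $V_1(q^r)$-invariants for large $r$. One can take $r=0$ if $q\nmid d_FN$.
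\end{lemma}
\begin{proof}
For $q\nmid d_FN$, the map is unique up to a scalar \cite{Pra}, and it is nonzero on the spherical vector by the unramified computation in \cite{Ich}. If $q$ is split and one component of $\psi$ above $q$ is unramified, apply Lemma~\ref{lem:split} to that component, with $W$ the characteristic function of $\delta^{-1}\cO_{F,q}^\times$.

In the remaining cases $q$ is admissible, so $\pi_q=\Ind(\mu_1,\mu_2)\otimes\pi_2$ with $\mu_1,\mu_2$ unramified. By Frobenius reciprocity, the associated trilinear form is $\int_{B\backslash\GL_2}f(h)\,b(hW_2,hW)\,dh$ for a nonzero $B$-equivariant pairing $b$ on $\pi_2\otimes\Theta_{\psi,q}^\vee$. The argument of Lemma~\ref{lem:split} shows that, on compactly supported Kirillov functions, $b$ is a nonzero multiple of $\int W_2(y)W(-y)\mu_1(y)|y|^{-1/2}d^\times y$. Take $W_2=W=1_{\Z_q^\times}$, and let $f$ be the $V_1(q^r)$-invariant section supported on $B\cdot V_1(q^r)$, with $r$ large.
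\end{proof}

\section{A first nonzero period}\label{sec:seed}

Let $X$ be the group of characters of $\A_\K^\times/\K^\times\A^\times$ that are trivial on $\K_q^\times$ for every non-split prime $q$. This section is devoted to the following result.

\begin{theorem}\label{thm:seed}
Assume {\rm(G)} and {\rm(H1)}. Then some character in $\psi X$ occurs.
\end{theorem}

\subsection{Binary theta series as diagonal restrictions}
By (H1), the Hilbert symbol $(d_F,-D)_v$ is trivial for all $v$, so $d_FD$ is a norm from $F$. The form $\tr(\beta y^2)$ on $F$ has determinant $d_F\Nm(\beta)$. We can therefore choose a totally positive $\beta\in F$ and an isometry
\[
(F,\tr(\beta y^2))\simeq(\K,\Nm_{\K/\Q}),
\]
by which we identify the two $\Q$-vector spaces.

Let $H=\SL_2/\Q$, and let $\tilde G_v$, $\tilde G_\A$ be the metaplectic double covers of $\SL_2(F_v)$, $\SL_2(\A_F)$. They split, canonically and compatibly, over unipotent subgroups, over $\SL_2(F)$, and over $\SL_2(\cO_{F,q})$ for odd $q$. They also split uniquely over $H$, because the Hilbert symbol of $F_v$ is trivial on $\Q_v^\times\times\Q_v^\times$. Let $\omega$ be the Weil representation of $\tilde G_\A$ on $\mathcal S(\A_F)$ attached to $\beta y^2$. An element $t$ above $t(a)$ acts by $\omega(t)\Phi(y)=\chi_\omega(t)|a|_F^{1/2}\Phi(ay)$, with $\chi_\omega$ a genuine unitary character. The restriction of $\omega$ to $H$ is the Weil representation of $(\K,\Nm_{\K/\Q})$.

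Put $\Pi=\pi^+\otimes\overline\omega$. For $x=\phi\otimes\overline\Phi\in\Pi$ let $\varphi_x=\phi\,\overline{\theta_\Phi}$, a rapidly decreasing genuine function on $\SL_2(F)\backslash\tilde G_\A$. Put $P(\varphi)=\int_{H(\Q)\backslash H(\A)}\varphi$. The group $\A_\K^\times$ acts on smooth vectors, normalizing the action of $H(\A)$, by
\[
z\cdot x=|\Nm z|^{1/2}\,\pi(d(\Nm z))\phi\otimes\overline{\Phi(z\,\cdot\,)} .
\]

\begin{defn}
For a non-split prime $q$, a vector $x_q\in\Pi_q$ is \emph{of type $\psi$} if every $H(\Q_q)$-invariant functional kills $z\cdot x_q-\psi_q(z)x_q$ for all $z\in\K_q^\times$. A vector $x_\infty$, finite under the maximal compact subgroup, is of type $\psi$ if for some $k'\ge2$ we have $z\cdot x_\infty=z^{1-k'}x_\infty$ whenever $|z|=1$.
\end{defn}

\begin{lemma}\label{lem:vanish}
Suppose that no character in $\psi X$ occurs. Then $P(\varphi_x)=0$ for every $x=\otimes x_v$ that is of type $\psi$ at all non-split places.
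\end{lemma}
\begin{proof}
The smooth function $z\mapsto P(\varphi_{z\cdot x})$ is $\K^\times$-invariant. An element $a\in\A^\times$ acts on $\Pi$ as $\psi(a)t(a)$, so this function has a Fourier expansion in self-dual characters $\psi'$. Only characters $\psi'\in\psi X$ of weight $k'$ can appear. By the theta construction of $\Theta_{\psi'}$, the coefficient of $\psi'$ is the Petersson product of $\phi|_{\GL_2(\A)}$ with a vector of $\Theta_{\psi'}$, or a sum of such products. So it vanishes.
\end{proof}

\subsection{Local functionals}
Call $w:\Q_v^\times\to S^1$ a \emph{Weil function} if it is continuous and $w(cc')=w(c)w(c')(c,c')_v$. The normalized Weil index is one, and the others are its twists by unitary characters. For odd $q$, we say $w$ is unramified if it is trivial on $\Z_q^\times$. A \emph{global Weil function} is the product of the local Weil indices and a unitary Hecke character of $\Q$. It is trivial on $\Q^\times$.

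If $h\in\tilde G_v$ has bottom row $(y_1,y_2)$, put $c(h)=(y_1y_2^\sigma-y_1^\sigma y_2)/2\delta\in\Q_v$. Let $\gamma_c=\left(\begin{smallmatrix}1&0\\c\delta&1\end{smallmatrix}\right)$. Every $h$ with $c(h)=c\ne0$ is uniquely $\zeta u\gamma_ch_0$, with $\zeta=\pm1$ in the kernel of the covering, $u\in U(F_v)$ and $h_0\in H(\Q_v)$. Put $\Upsilon_w(h)=\zeta w(c)$.

For $t$ above $t(a)$, write $t\gamma_1=\zeta(t)\,u\gamma_{1/\Nm a}h_0$. Conjugation by $d(c)^{-1}$ lifts to $\tilde G_v$. It sends $\gamma_{c'}$ to $\gamma_{cc'}$, preserves $U$ and $H$, and multiplies $t$ by the Hilbert symbol $(c,a)_{F_v}=(c,\Nm a)_v$. Therefore
\[
\Upsilon_w(t\gamma_c)=\zeta(t)(c,\Nm a)_v\,w(c/\Nm a)=\zeta(t)\,w(1/\Nm a)\,\Upsilon_w(\gamma_c).
\]
It follows that $\chi_w(t)=\zeta(t)w(1/\Nm a)^{-1}$ is a genuine character of the torus, and $\chi_{w\eta}=\chi_w\cdot(\eta\circ\Nm)$. For global $w$, the character $\chi_w$ is automorphic, since for $a\in F^\times$ the decomposition takes place in $\SL_2(F)$.

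Let $I_v(w,s)$ be the normalized induction of $\chi_w|\cdot|_F^s$. It is irreducible for $0<\re s<1/2$. We define an $H(\Q_v)$-invariant functional on it by
\begin{equation}\label{eq:J}
J_v(w,s)f=\int_{B\backslash\SL_2(F_v)}f\,\Upsilon_w\,|c|^{s-1}
=\sum_{c\in\Q_v^\times/\Nm F_v^\times}w(c)|c|^{1+s}\int_{T_c\backslash H(\Q_v)}f(\gamma_ch)\,dh .
\end{equation}
Here $T_c=H\cap\gamma_c^{-1}B\gamma_c$ is a copy of the norm one torus of $F$, and the measures are chosen compatibly. Since $c$ vanishes simply along $\mathbb P^1(\Q_v)\subset\mathbb P^1(F_v)$, the integral converges for $\re s>0$. Sections supported on one open orbit show that $J_v(w,s)\neq0$. They also show that $J_v(w,s)$ and $J_v(w\varepsilon_F,s)$ are linearly independent when $F_v$ is a field.

Let $W^\beta_\phi$ be the Whittaker function of $\phi$ for the additive character scaled by $\beta$. For $x=\phi\otimes\overline\Phi$ put $f_x(h)=W^\beta_\phi(h)\overline{\omega(h)\Phi(1)}$, and define an equivariant map $R_v(w,s):\Pi_v\to I_v(w,s)$ by
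\[
R_v(w,s)x\,(h)=\int_{F_v^\times}f_x(th)\,\chi_w(t)^{-1}|a|_F^{-1-s}\,d^\times a\qquad(t\text{ above }t(a)).
\]
By temperedness it converges for $\re s<1/2$. It is nonzero, as one sees by taking $\Phi$ concentrated near $1$. In the strip $0<\re s<1/2$ it is therefore surjective, and
\[
Z_v(w,s)=J_v(w,s)\circ R_v(w,s)
\]
is a nonzero $H(\Q_v)$-invariant functional on $\Pi_v$, holomorphic in $s$.

\begin{lemma}\label{lem:unr}
Let $q\nmid2d_FN$, let $w$ be unramified, and let $f^\circ\in I_q(w,s)$ be the spherical section with $f^\circ(1)=1$.
\begin{enumerate}
\item $J_q(w,s)f^\circ$ is a power series in $q^{-s}$ with positive constant term. It does not change if $w$ is twisted by the unramified quadratic character.
\item Suppose that $\beta$ is a unit at $q$, and let $x^\circ$ be the product of the spherical vectors. Then
\[
R_q(w,s)x^\circ=f^\circ\prod_{\fq\mid q}\bigl(1+\eta_\fq A_\fq\,\Nm\fq^{\,s-1/2}+\cdots\bigr),
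\]
each factor being a power series in $\eta_\fq\Nm\fq^{\,s}$. Here $\eta_\fq=(\chi_\omega\chi_w)^{-1}(\fq)$ has absolute value one, and $A_\fq\in\mathbb R$ is the trace of the Satake parameter of $\pi_\fq$ in the three-dimensional adjoint representation.
\end{enumerate}
\end{lemma}
\begin{proof}
If $h\in\SL_2(\cO_{F,q})$ and $c(h)$ is a unit, then the decomposition of $h$ takes place in $\SL_2(\cO_{F,q})$, so $\Upsilon_w(h)=1$. This shows that $\chi_w$ is unramified, and gives the first assertion.

Let $u\in\Z_q^\times$ be a non-square and $w'=w\cdot(u,\,\cdot\,)_q$. The function $f^\circ(d(u)^{-1}hd(u))$ is the spherical section of $I_q(w',s)$. Since $w'(c)=w(uc)$, the substitution $c\mapsto uc$ in \eqref{eq:J} proves the invariance. Part (2) is the formula for the spherical Whittaker function.
\end{proof}

\subsection{The non-split places}

\begin{prop}\label{prop:local}
Assume {\rm(H1)}, and let $v$ be non-split. There are a Weil function $w$ and a vector $x_v$ of type $\psi$ such that $Z_v(w,s)x_v$ is not identically zero. For $v=\infty$ any $w$ will do, and for primes $v\nmid2d_FN$ any unramified $w$ will do.
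\end{prop}
\begin{proof}
Let $v=\infty$. The functional $Z_\infty$ is nonzero on some eigenspace for the circle $|z|=1$. The eigencharacter is odd, because $z=-1$ acts as $-t(-1)$. The central element of $\tilde G_\infty$ above $t((1,-1))$ acts on $\Pi_\infty$, up to a scalar, by a reflection of $\K_\infty$, and it preserves the line spanned by $Z_\infty$. So $Z_\infty$ is also nonzero on the opposite eigenspace. One of the two consists of vectors of type $\psi$.

Let $v=q\nmid2d_FN$. The norm form of $\K_q$ takes only values of even valuation, so $\beta$ has even valuation at the primes above $q$. Write $\beta=u\beta_1^2$ with $u$ a unit. The self-dual lattice $\beta_1^{-1}\cO_{F,q}$ must be $\cO_{\K,q}$. The product of its characteristic function with the spherical vector of $\pi_q$ is of type $\psi$. Lemma~\ref{lem:unr} applies to it after a translation by $t(\beta_1)$.

In the remaining case $v=q$ is admissible. Write $\pi_q=\pi_1\otimes\pi_2$ and $\omega_q=\omega_1\otimes\omega_2$, with $\pi_1=\Ind(\mu_1,\mu_2)$ unramified. Put $\mu=\mu_1/\mu_2$. Since $a_\fq(g)\neq0$, either $\mu^2\ne1$ or $\mu=1$. Here $R_q=R_1\otimes R_2$, and \eqref{eq:J} gives
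\[
Z_q(w,s)(x_1\otimes x_2)=\int_{B\backslash H(\Q_q)}R_1x_1\cdot\mathcal MR_2x_2 ,
\]
where $\mathcal M$ is a nonzero multiple of the standard intertwining operator. Both $R_1$ and $\mathcal MR_2$ are nonzero meromorphic families of equivariant maps. We choose $w$ so that $\chi_w=\mu\chi_{\omega}^{-1}$ on the first factor, and compute their leading coefficients at $s=1/2$.

For small $a$ and $W_1$ in the Whittaker model of $\pi_1$ we have
\[
W_1(t(a)h)=\begin{cases}|a|\bigl(\mu(a)f(h)+\mu(a)^{-1}f'(h)\bigr)&\text{if }\mu^2\ne1,\\
|a|\bigl(\mathrm{ord}(a)f(h)+f'(h)\bigr)&\text{if }\mu=1.\end{cases}
\]
In both cases $W_1\mapsto f$ is a $\GL_2(\Q_q)$-isomorphism onto $\Ind(\mu_1,\mu_2)$. So $R_1$ has a pole at $s=1/2$, with leading coefficient proportional to $f(h)\overline{\omega_1(h)\Phi_1(0)}$.

The leading coefficient of $\mathcal MR_2$, evaluated at $1$, is a nonzero $U$-invariant functional $b$ on $\pi_2\otimes\overline\omega_2$. The torus acts on $b$ by a character of absolute value $|a|^{1/2}$. The $U$-coinvariants of $\pi_2\otimes\overline\omega_2$ contain $C_c^\infty(\Q_q^\times)$, via $W_2(t(a))\overline{\Phi_2(a)}$ for $\Phi_2(0)=0$. The quotient is a twist of the Jacquet module of $\pi_2$, with exponents $|a|^{3/2}$ or $|a|^{5/2}$. Hence $b$ is unique up to a scalar. It is the convergent integral of $W_2(t(a))\overline{\Phi_2(a)}$ against a unitary character.

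Pairing the two leading coefficients, we find that a Laurent coefficient of $Z_q(w,s)$ is a nonzero multiple of
\[
Z^*(W_1\otimes W_2\otimes\overline\Phi)=\int_{U\backslash H(\Q_q)}f(h)W_2(h)\,\overline{\omega(h)\Phi(y_0)}\,dh,\qquad y_0=(0,1)\in F_q .
\]
Take $W_2$ with $W_2(1)\neq0$, and let $\Phi$ be the characteristic function of a small neighbourhood of $y_0$. Let $U_0^-$ be a compact open group of lower unipotent matrices fixing $W_2$ and $\Phi$, and let $f$ be the $U_0^-$-invariant section supported on $BU_0^-$. For this vector $x$,
\[
\int_{\K_q^\times/\Q_q^\times}\overline{\psi_q(z)}\,Z^*(z\cdot x)\,dz
=C\int_{\K_q^\times}\rho(z)\,W_2(d(\Nm z))\,\overline{\Phi(zy_0)}\,d^\times z
\]
for some $C\neq0$ and a quasi-character $\rho$ independent of $x$. This is nonzero if the neighbourhood is small enough. The group $\K_q^\times/\Q_q^\times$ is compact, so the left side is $Z^*(x_q)$ for a finite sum $x_q$ of multiples of translates of $x$. This $x_q$ is of type $\psi$.
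\end{proof}

\subsection{The continuous spectrum}
Fix a split prime $\ell_0\ge5$ that is inert in $F$. Let $w$ be a global Weil function such that
\begin{equation}\label{eq:aux}
\chi_w\text{ is non-trivial on }t(\Z_{\ell_0}^\times)\subset H(\Q_{\ell_0}).
\end{equation}
Let $\Sigma$ be a finite set of places containing $\infty$ and the divisors of $2d_FN\ell_0$, outside which $\beta$ is a unit and $w$ is unramified. Let $R^\Sigma(w,s)$ and $J^\Sigma(w,s)$ be the products over $q\notin\Sigma$ of the scalars in Lemma~\ref{lem:unr}, with measures normalized so that the constant terms are $1$. They converge and are nonzero for $\re s\ll0$ and $\re s\gg0$, respectively.

\begin{prop}\label{prop:spectral}
The function $R^\Sigma(w,s)$ continues meromorphically to $\re s<1/2$. Suppose that no character in $\psi X$ occurs, and let $(x_v)_{v\in\Sigma}$ be of type $\psi$ at the non-split places. Then for $0<\re s<1/2$,
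\[
\sum_{\eta\in\{1,\,\varepsilon_F,\,\varepsilon_\K,\,\varepsilon_F\varepsilon_\K\}}R^\Sigma(w\eta,s)\prod_{v\in\Sigma}Z_v(w\eta,s)x_v=0 .
\]
\end{prop}
\begin{proof}
Complete $(x_v)$ by the vectors $x^\circ$, and put $\varphi=\varphi_x$. We may replace $x_{\ell_0}$ by its projection to the Bernstein component of $I_{\ell_0}(w,s)$, as this changes no term of the sum. We use the spectral theory of \cite{MW}, which includes covering groups.

\emph{Step 1: truncation.} Let $\varphi_U$ be the constant term along $U(\A_F)$. For a large fixed $Y$ put
\[
P^Y(\varphi)=\int_{H(\Q)\backslash H(\A)}\Bigl(\varphi(h)-\sum_{\gamma\in B(\Q)\backslash H(\Q)}\varphi_U(\gamma h)1_{\mathrm{ht}(\gamma h)>Y}\Bigr)dh .
\]
A function of uniform moderate growth differs from its constant term by a rapidly decreasing function on Siegel sets, with bounds given by finitely many seminorms \cite[I.2]{MW}. So $P^Y$ is continuous on such functions of fixed level and growth, and in particular on the smooth vectors of $L^2$ of fixed level.

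By \eqref{eq:aux}, the group $t(\Z_{\ell_0}^\times)$ has no invariants in the Jacquet modules of our Bernstein component. Hence $\varphi_U$ has mean zero under left translation by it, and $P^Y(\varphi)=P(\varphi)$. The same holds for $\mathbf T\varphi$, where $\mathbf T$ is any polynomial in the spherical Hecke operators of $\tilde G_q$ at split primes $q\notin\Sigma$. Lemma~\ref{lem:vanish} imposes no condition at those primes, so $P^Y(\mathbf T\varphi)=0$.

\emph{Step 2: separation.} These Hecke operators are bounded, self-adjoint and commuting. For a Borel subset $\Omega$ of their joint spectrum, let $\varphi_\Omega$ be the spectral projection of $\varphi$. It is a smooth vector, and $\Omega\mapsto P^Y(\varphi_\Omega)$ is a finite complex measure. This measure kills all polynomials, so it is zero.

The discrete spectrum contributes countably many atoms to it. The continuous spectrum contributes a non-atomic measure, which must therefore vanish by itself. That measure is the pushforward of a constant multiple of $j(\chi)\,d\chi$, where
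\[
j(\chi)=P^Y\bigl(E(\hat\varphi(\chi))\bigr).
\]
Here $\chi$ runs over the unitary genuine automorphic characters of the torus, and $\hat\varphi(\chi)\in\Ind\chi$ is defined by pairing $\varphi$ with Eisenstein series. The function $j$ is Weyl-invariant, and $j(\chi|\cdot|^s)$ is meromorphic in $s$.

Suppose that $\chi_\omega\rho$ and $\chi_\omega\rho'$ give the same point of the joint spectrum. Then the Hecke characters $\rho,\rho'$ of $F$, pulled back to $F\K$, satisfy $\rho+\rho^{-1}=\rho'+\rho'^{-1}$ on a set of primes of density one. Hence $\rho'$ is $\rho^{\pm1}$ or $\rho^{\pm1}\cdot(\varepsilon_\K\circ\Nm)$. We conclude that
\begin{equation}\label{eq:jj}
j(\chi_w|\cdot|^s)+j(\chi_{w\varepsilon_\K}|\cdot|^s)=0
\end{equation}
for almost all imaginary $s$, and hence for all $s$.

\emph{Step 3: unfolding.} We have $\varphi_U(h)=\sum_{a\in F^\times}f_x(t(a)h)$. So for $\re s\ll0$, and for any $x$,
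\[
\hat\varphi(\chi_w|\cdot|^s)=R^\Sigma(w,s)\bigotimes_{v\in\Sigma}R_v(w,s)x_v\otimes\bigotimes_{q\notin\Sigma}f^\circ .
\]
This continues $R^\Sigma$, and the identity, to $\re s<1/2$.

Now let $f\in I(w,s)$ with $\re s\gg0$. The orbits of $H(\Q)$ on $\mathbb P^1(F)$ are $\mathbb P^1(\Q)$ and those of the $\gamma_c$, for $c\in\Q^\times/\Nm F^\times$. In $P^Y(E(f))$, the first orbit and the truncation together contribute the integral of $f1_{\mathrm{ht}\le Y}-\mathcal Mf1_{\mathrm{ht}>Y}$ over $B(\Q)\backslash H(\A)$, where $f+\mathcal Mf$ is the constant term of $E(f)$. This vanishes by \eqref{eq:aux}. The other orbits contribute a fixed volume times $\sum_c\int_{T_c(\A)\backslash H(\A)}f(\gamma_ch)\,dh$. Since $\Q^\times/\Nm F^\times$ is the kernel of $\varepsilon_F$ on $\A^\times/\Nm\A_F^\times$, we get
\[
P^Y(E(f))=C\sum_{\eta\in\{1,\varepsilon_F\}}\prod_vJ_v(w\eta,s)f_v ,
\]
with $C\ne0$ independent of $w$. By Lemma~\ref{lem:unr}(1), $J^\Sigma(w\eta,s)$ is the same for all four characters $\eta$. The last formula continues it to $\re s>0$. Substituting both formulae into \eqref{eq:jj} and dividing by $J^\Sigma$ proves the proposition.
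\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
Suppose that no character in $\psi X$ occurs. An unramified twist of a local Weil function only shifts $s$, and a Dirichlet character can have any restriction to $\widehat\Z^\times$. So there is a global $w$ satisfying \eqref{eq:aux} whose non-split components are as in Proposition~\ref{prop:local}. Let $S$ be the set of non-split places in $\Sigma$. Fix the vectors $x_v$, $v\in S$, of that proposition, and put $Z_S(w,s)=\prod_{v\in S}Z_v(w,s)x_v\not\equiv0$.

Given $s$ in the strip, choose $x_v$ at the split places of $\Sigma$ with $Z_v(w,s)x_v\ne0$ and $Z_{\ell_0}(w\varepsilon_F,s)x_{\ell_0}=0$. Since $\varepsilon_\K$ is trivial at split places, Proposition~\ref{prop:spectral} becomes
\[
Q(w,s):=\frac{R^\Sigma(w,s)}{R^\Sigma(w\varepsilon_\K,s)}=-\frac{Z_S(w\varepsilon_\K,s)}{Z_S(w,s)} .
\]
The left side is an Euler product over the inert primes outside $S$. The right side depends only on the components of $w$ in $S$.

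Let $q\notin\Sigma$ be inert in $\K$ and split in $F$ as $\fq\fq^\sigma$. Choose a prime $\ell_1\notin\Sigma$ that is a non-residue modulo $q$, and is congruent to $1$ modulo $8$ and modulo every prime in $S$. Then $\ell_1$ is split. The quadratic character $\eta$ of conductor $\ell_1$ is trivial at the places in $S$, and $\eta(q)=-1$. Applying the above to $w\eta$ and $\Sigma\cup\{\ell_1\}$ gives $Q(w\eta,s)=Q(w,s)$.

By continuation, this is an identity of Dirichlet series for $\re s\ll0$. The coefficient of $q^{s-1/2}$ in $Q(w,s)$ is $2(\eta_\fq A_\fq+\eta_{\fq^\sigma}A_{\fq^\sigma})$, and in $Q(w\eta,s)$ it is the negative of this. So it is zero, and $A_\fq^2=A_{\fq^\sigma}^2$ for all such $q$.

As $g$ is not CM, the projective image of $\rho_g$ is Zariski dense in $\mathrm{PGL}_2$. By (G) and Goursat's lemma, that of $\rho_g\times\rho_{g^\sigma}$ is dense in $\mathrm{PGL}_2\times\mathrm{PGL}_2$. This group is connected, so the image of the coset $G_F\smallsetminus G_{F\K}$ is dense too. By Chebotarev's theorem, the squares of the two adjoint traces then agree on all of $\mathrm{PGL}_2\times\mathrm{PGL}_2$, which is absurd.
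\end{proof}

\section{Propagation along the split primes}\label{sec:prop}

\subsection{One prime}
Let $\ell$ be a split prime, and let $\iota:\overline\Q\hookrightarrow\overline\Q_\ell$ induce the prime $\fl$ of $\K$. Let $\Gamma_\ell$ be the Galois group of the anticyclotomic $\Z_\ell$-extension, viewed as a quotient of $\A_{\K,f}^\times$. Put $\Lambda_\ell=\cO[\![\Gamma_\ell]\!]$, for a large enough ring of $\ell$-adic integers $\cO$.

A character $\chi$ of $\A_\K^\times/\K^\times\A^\times$ has $\chi_\infty(z)=(z/\bar z)^{-j(\chi)}$ for an integer $j(\chi)$. Its avatar is $\hat\chi(y)=\iota(\chi(y))(y_\fl/y_\flb)^{-j(\chi)}$. Let $X_\iota$ be the group of those $\chi$ for which $\hat\chi$ factors through $\Gamma_\ell$. Non-split primes split completely in the anticyclotomic $\Z_\ell$-extension, so $X_\iota\subset X$. Define a character of $\Z_\ell^\times=\cO_{\K,\flb}^\times$ by
\[
\varrho_\psi(m)=\psi_\flb(m)\,m^{k/2-l},\qquad\text{so that}\quad\varrho_{\psi\chi}(m)=\varrho_\psi(m)\hat\chi(m).
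\]

A \emph{tame vector} is a vector $\phi^\ell\in\bigotimes_{q\neq\ell}\pi_q$ with algebraic Kirillov function, fixed by $\prod_{q\ne\ell}U(\Z_q)$, on which $\prod_{q\ne\ell}d(\Z_q^\times)$ acts by a character $\epsilon'^{-1}$. It \emph{detects} $\psi$ if $\pr_\psi$ is nonzero on $\pi_\infty^+\otimes\phi^\ell\otimes\pi_\ell$. Every character that occurs is detected by some tame vector: translate by a suitable $d(y)$, then decompose into eigenvectors.

Fix a tame vector. Let $\phi_\ell$ have as Kirillov function the characteristic function of
\begin{equation}\label{eq:set}
\{\nu\in F_\ell: n(\nu)\in\ell\Z_\ell,\ m(\nu)\in\Z_\ell^\times\}\subset F_\ell^\times,
\end{equation}
and put $\phi=\phi^\ell\otimes\phi_\ell$. With $e=\lim U_\ell^{r!}$, define
\begin{equation}\label{eq:measure}
\mu_\phi(\varrho)=e\sum_{n,m}a(n,m)\varrho(m)\qq^n .
\end{equation}
For locally constant $\varrho$, the sum is the diagonal restriction of a classical Hilbert cuspform. So $\mu_\phi$ is a bounded measure with values in ordinary $\ell$-adic cuspforms of a fixed tame level.

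Let $\epsilon_\psi$ be the finite order Hecke character of $\Q$ equal to $\epsilon'\psi_\flb^{-1}$ on $\widehat\Z^\times$. Let $f_\psi$ be the ordinary $\ell$-stabilized newform of $\Theta_\psi\otimes\epsilon_\psi$. As $\chi$ runs over $X_\iota$, the forms $f_{\psi\chi}$ are the specializations at $\hat\chi$ of a CM Hida family $\hf\in\Lambda_\ell[\![\qq]\!]$. The series $\mu_\phi(\varrho_{\psi\chi})$ are likewise the specializations of some $\mathcal G\in\Lambda_\ell[\![\qq]\!][1/\ell]$.

Suppose that $\psi\chi$ has weight $2l+2j$ with $j\geq0$. Let $\phi_\chi$ be obtained from $\phi$ by multiplying the Kirillov function at $\ell$ by $(\psi\chi)_\flb(m(\nu))$. The operator $e$ kills the terms of $Q_j(n,m)$ that are divisible by $n$, so \eqref{eq:RC} gives
\[
\mathcal G(\hat\chi)=e\,[g_{\phi_\chi}]_j .
\]
The adelization of $[g_{\phi_\chi}]_j$ is the restriction of $v_j\otimes\phi_\chi$, twisted by $\epsilon_{\psi\chi}\circ\det$. In particular $\mathcal G$ is an ordinary $\Lambda_\ell$-adic cuspform with the same weight and character as $\hf$.

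We use Hida's control theorem, valid for every prime $\ell$ (\cite[Ch.~7]{Hid}, \cite{Wil}): ordinary $\Lambda_\ell$-adic cuspforms of given tame level form a finite free module, which specializes isomorphically to the classical ordinary forms at arithmetic points of weight $\geq2$. At such a point the $f_{\psi\chi}$-isotypic part has as a basis the forms $f_{\psi\chi}(\qq^d)$, and these lift to the $\hf(\qq^d)$. So the $\hf$-isotypic part of $\mathcal G$ is
\[
\mathcal G_\hf=\sum_d\mathscr L_d\cdot\hf(\qq^d),\qquad\mathscr L_d\in\mathrm{Frac}\,\Lambda_\ell,
\]
where the $\mathscr L_d$ are regular at arithmetic points, and
\begin{equation}\label{eq:interp}
\mathcal G_\hf(\hat\chi)=e\bigl(\pr_{\psi\chi}(v_j\otimes\phi_\chi)\otimes\epsilon_{\psi\chi}\bigr).
\end{equation}
The $\mathscr L_d$ are twisted triple product $\ell$-adic $L$-functions of the kind studied in \cite{BF,Ish}.

\begin{prop}\label{prop:one}
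Suppose that $\phi^\ell$ detects some character in $\psi X_\iota$. Then $\mathcal G_\hf\neq0$, and all but finitely many characters in $\psi X_\iota$ of weight $\ge2l$ occur.
\end{prop}
\begin{proof}
Let $\psi\chi$ be detected. Evaluation at $1$ on $\Ind((\psi\chi)_\flb,(\psi\chi)_\fl)\otimes\epsilon_{\psi\chi}$ is a $U_\ell$-eigenfunctional whose eigenvalue is the unit root. It is therefore unchanged by $e$. By Lemma~\ref{lem:split} it does not kill $\pr_{\psi\chi}(v_j\otimes\phi_\chi)$, since the integrand there is the characteristic function of $\Z_\ell^\times$. So $\mathcal G_\hf\ne0$ by \eqref{eq:interp}. A nonzero element of $\Lambda_\ell$ has finitely many zeros, and \eqref{eq:interp} gives the second assertion.
\end{proof}

\subsection{All primes}

\begin{lemma}\label{lem:generate}
As $\ell$ runs over the split primes and $\iota$ over all embeddings, the groups $X_\iota$ generate $X$.
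\end{lemma}
\begin{proof}
By Pontryagin duality, it suffices to show that an id\`ele $y$ killed by every $X_\iota$ is killed by $X$. Put $\gamma=y_\infty/\bar y_\infty$, and fix $\iota$. The finite order characters of $\Gamma_\ell$ lie in $X_\iota$, so $y_f$ has trivial image in $\Gamma_\ell$. Some character of $\Gamma_\ell$ is $u\mapsto u$ on an open subgroup of $\cO_{\K,\flb}^\times$, and it is the avatar of some $\chi\in X_\iota$ with $j(\chi)=1$. From $\chi(y)=1$ we see that $\gamma=\chi(y_f)$ is algebraic. From $\hat\chi(y_f)=1$ we get
\[
\iota(\gamma)=y_\fl/y_\flb\in\Q_\ell .
\]
This holds for all $\iota$, so every split prime splits completely in $\Q(\gamma)$. By Chebotarev's theorem $\gamma\in\K$. Write $\gamma=a/\bar a$ with $a\in\K^\times$. Then $y/a$ is invariant under conjugation at $\infty$ and at every split prime, so it is killed by $X$.
\end{proof}

\begin{theorem}\label{thm:occur}
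Assume {\rm(G)} and {\rm(H1)}. For every split $\ell$ and every $\iota$, all but finitely many characters in $\psi X_\iota$ of weight $\ge2l$ occur. In particular, Theorem~\ref{B} holds.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:seed}, some $\psi_0\in\psi X$ occurs. By Lemma~\ref{lem:generate}, $\psi=\psi_0\chi_1\cdots\chi_r$ with $\chi_i\in X_{\iota_i}$. The group $X_\iota$ has finite index in the group of anticyclotomic characters of conductor dividing $c\ell^\infty$, for any $c$, and similarly for each $X_{\iota_i}$. So there is $\rho\in X_\iota\cap\bigcap_iX_{\iota_i}$ with $j(\rho)>0$.

Proposition~\ref{prop:one} for $\iota_1$ shows that $\psi_0\chi_1\rho^n$ occurs for large $n$. Repeating this with $\iota_2,\dots,\iota_r$, we find that $\psi\rho^n$ occurs for some $n$. One more application, for $\iota$, proves the first assertion.

The characters in Theorem~\ref{B} lie in finitely many cosets $\psi'X_\iota$, and each $\psi'$ satisfies (H1). So that theorem follows from \eqref{eq:ichino}.
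\end{proof}

\section{Big Hirzebruch--Zagier classes}\label{sec:class}

Now let $p$ be as in Theorem~\ref{A}, and let $\hf$ be the CM Hida family through $\theta_\psi$. As in \cite[\S2]{ACR25}, let $\V^\dag$ be the self-dual twist of $\V_\hf\otimes\As(V_g)$, and let $\V^f\subset\V^\dag$ be the twist of $\mathrm{Fil}^1\V_\hf\otimes\As(V_g)$. By Shapiro's lemma, $\kappa_{\psi,g,\infty}$ is a class in $H^1(\Q,\V^\dag)$. We prove a local strengthening of Theorem~\ref{A}(1).

\begin{theorem}\label{thm:class}
Assume {\rm(G), (H1), (H2)}. For a suitable level $M$ and suitable test vectors, the image of $\kappa_{\psi,g,\infty}$ in $H^1(\Q_p,\V^\dag/\V^f)$ is not $\Lambda$-torsion.
\end{theorem}

Put $\zeta_\alpha=e^{2\pi i/p^\alpha}$. We use these roots of unity to omit Tate twists where they play no role.

\subsection{The cycles}
We recall what we need from \cite[\S\S4--5]{ACR25}. Let $Y_\alpha$ and $S_\alpha$ be the modular curve and the Hilbert modular surface of level $Mp^\alpha$ used there. Let $\mathbb Y_\alpha$ be the modular curve of $\Gamma_1(M)\cap\Gamma(p^\alpha)$. For $b\in\Z_p^\times$, the cycle $\Delta_\alpha[-1,-2b\delta]\subset Y_\alpha\times S_\alpha$ is the image of $\mathbb Y_\alpha$ under $\tau\mapsto(\tau,\gamma\tau)$. Here $\gamma\in\SL_2(\cO_F)$ is congruent to $1$ modulo $M$, and has bottom row $(1,b\delta)$ modulo $p^\alpha$.

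The class $\kappa_\infty[t_0,t_1]$ is built from the cycles $\Delta_\alpha[t_0,t_1]$ as follows. One makes them null-homologous by a Hecke operator $\mathbf t_0$ on $Y_\alpha$, which is nonzero on $\hf$. One then takes Abel--Jacobi images, applies the Atkin--Lehner map $\lambda_\alpha:z\mapsto-1/(Mp^\alpha z)$ to both factors, and applies $(U_p',U_p')^{-\alpha}e'$.

The class $\kappa_{\psi,g,\infty}$ is the $(\hf,g)$-projection of a sum of the $\kappa_\infty[t_0,t_1]$ over Teichm\"uller pairs, with weights that are equivariant for the diamond operators. These operators act by $(t_0,t_1)\mapsto(z_0z_1t_0,\Nm(z_1)t_1)$. They have two orbits, told apart by the square class of $\Nm(t_0)/\delta t_1$. Hence $\kappa_{\psi,g,\infty}$ is the projection of
\begin{equation}\label{eq:two}
C_1\kappa_\infty[-1,-2b_1\delta]+C_2\kappa_\infty[-1,-2b_2\delta],
\end{equation}
where $C_1,C_2\in\cO$ are nonzero, $b_1\in\Z_p^\times$ is a square and $b_2\in\Z_p^\times$ is not. These constants do not depend on $M$ or on the test vectors.

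The projection to $g$ is given by the usual moment maps. Let $\mathcal L$ be the integral local system of weight $l$, and let $\xi\in H^2_c(S_{1,\overline\Q},\mathcal L)$ lie in the eigenspace of the ordinary $p$-stabilization of $g$. Contraction with the level structure gives classes $\xi_n\in H^2_c(S_{n,\overline\Q},\cO/p^n)$. The coordinates of the maps $\varprojlim_\alpha H^2(S_{\alpha,\overline\Q},\cO)\to\As(V_g)$ attached to test vectors are the pairings with the systems $(\xi_n)$.

From now on we only use exponents $\alpha$ with $p^\alpha\equiv1\pmod M$. Represent $b$ by an integer modulo $p^\alpha$. Multiplying out shows that
\[
\begin{pmatrix}0&-1\\Mp^\alpha&0\end{pmatrix}\gamma=W\begin{pmatrix}1&b\delta\\0&p^\alpha\end{pmatrix},
\]
where $W$ is integral of determinant $M$, congruent to $\left(\begin{smallmatrix}0&-1\\0&0\end{smallmatrix}\right)$ modulo $M$ and to $\left(\begin{smallmatrix}-1&*\\0&*\end{smallmatrix}\right)$ modulo $p^\alpha$. Let $S_n'$ be the surface of level $\Gamma_1(Mp^n)\subset\SL_2(\cO_F)$. For $\alpha\geq n$, all these matrices induce the same tame Atkin--Lehner map $W:S'_n\to S_n$. So $(1,\lambda_\alpha)_*\Delta_\alpha[-1,-2b\delta]$, pushed to $Y_\alpha\times S_n$, is parametrized by the natural map $\mathrm{p}:\mathbb Y_\alpha\to Y_\alpha$ and by $W\circ i_{\alpha,b}$, where
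\[
i_{\alpha,b}:\mathbb Y_\alpha\to S_n',\qquad\tau\mapsto\Bigl(\frac{\tau+b\delta}{p^\alpha},\frac{\tau-b\delta}{p^\alpha}\Bigr).
\]
On Fourier expansions, $i_{\alpha,b}$ is the substitution $(\qq,\xx)\mapsto(\qq^{1/p^\alpha},\zeta_\alpha^b)$.

Fix $n$. Let $L\ni\zeta_n$ be a finite extension of the completed maximal unramified extension $\breve\Q_p$, and put $L_\alpha=L(\zeta_\alpha)$. We allow $\xi$ to have coefficients in $\cO_{\C_p}$. For $L$ large enough, $\xi_n$ lifts to a class $\tilde\xi_n\in H^2_c(S_{n,L},\cO_L/p^n)$, where the coefficients are constant. Define
\[
z_{\alpha,b}=\mathrm p_*\,i_{\alpha,b}^*W^*\tilde\xi_n\in H^2(Y_{\alpha,L_\alpha},\cO_L/p^n)=H^1\bigl(L_\alpha,H^1(Y_{\alpha,\overline L},\cO_L/p^n)\bigr).
\]
The equality holds because $Y_\alpha$ is affine and $L_\alpha$ has cohomological dimension one. By the projection formula, $z_{\alpha,b}$ is the slant product of $\tilde\xi_n$ with the class of our cycle. The Hochschild--Serre spectral sequence is multiplicative. So $\pm\mathbf t_0z_{\alpha,b}$ is the Abel--Jacobi image of $(\mathbf t_0,\lambda_\alpha)_*\Delta_\alpha[-1,-2b\delta]$, restricted to $L_\alpha$ and paired with $\xi_n$.

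\begin{prop}\label{prop:zero}
Part (2) of Theorem~\ref{A} holds.
\end{prop}
\begin{proof}
Let $q$ be the given prime, and write $M=M_0q^r$ with $q\nmid M_0$. As $q$ is inert in $F$ and prime to $\mathfrak N_g$, the $g$-eigenspace is spanned by pullbacks from tame level $M_0$ along the maps $z\mapsto q^iz$. The same is true after applying $W^*$. These maps are given by rational matrices. Their composites with $i_{\alpha,b}$ therefore factor through the corresponding degeneracy maps of $\mathbb Y_\alpha$, and pullback along those commutes with $\mathrm p_*$. So, after scaling $\xi$, every $z_{\alpha,b}$ is a sum of pullbacks from level $M_0p^\alpha$. Since $q\mid N_\psi$, some Hecke operator away from $M$ is nonzero on $\hf$ and kills the ordinary cohomology of tame level $M_0$. Its eigenvalue on $\hf$ annihilates $\kappa_{\psi,g,\infty}$.
\end{proof}

\subsection{A differential symbol}
Let $\cO_\alpha$ be the ring of integers of $L_\alpha$, with uniformizer $\varpi$. Normalize valuations by $v(p)=1$. The module $\Omega^1_{\cO_\alpha/\cO_L}$ is generated by $d\varpi$, and the valuation of its annihilator tends to infinity with $\alpha$. Its quotient by $d\zeta_\alpha$ is killed by the different of $L_\alpha/\breve\Q_p(\zeta_\alpha)$, whose valuation tends to zero \cite[\S3.2]{Tat}. So for large $\alpha$ there is an $\cO_L$-derivation
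\[
\partial:\cO_\alpha\to\cO_\alpha/p^{n+1},\qquad\partial\zeta_\alpha=p\zeta_\alpha,\qquad\partial\varpi\in(\varpi).
\]

Let $\mathcal E$ be the fraction field of the $p$-adic completion of $\cO_\alpha(\!(\qq)\!)$. It is a complete discretely valued field with uniformizer $\varpi$. Extend $\partial$ coefficientwise. A choice of $\partial\varpi/\varpi$ gives a homomorphism $\partial\log:\mathcal E^\times\to\cO_{\mathcal E}/p^{n+1}$ with $u\,\partial\log u=\partial u$ for integral $u$. Put $\vartheta=\qq\,d/d\qq$ and
\[
\mathcal D\{u,u'\}=\frac{\vartheta u}{u}\,\partial\log u'-\frac{\vartheta u'}{u'}\,\partial\log u .
\]
This vanishes on $\{u,1-u\}$ if $u$ is integral and $1-u$ is a unit. The general case reduces to this one by symmetry and the identity $1-u=-u(1-u^{-1})$. So $\mathcal D$ is defined on $K_2(\mathcal E)$.

By the Merkurjev--Suslin theorem \cite{MS}, $K_2/p^n=H^2(\,\cdot\,,\mu_{p^n}^{\otimes2})$ for any field of characteristic zero. Pulling back along the Tate curve $\mathrm{Spec}\,\mathcal E\to Y_\alpha$ and extending linearly, we obtain
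\[
\mathcal D:H^2(Y_{\alpha,L_\alpha},\cO_L/p^n)\longrightarrow(\cO_\alpha/p^n)(\!(\qq)\!).
\]
Write $a_r$ for the coefficient of $\qq^r$.

\begin{lemma}\label{lem:D}
\leavevmode
\begin{enumerate}
\item Let $\mathrm{cor}_r$ be the norm on $K_2(\mathcal E)$ along $V_r:\qq\mapsto\qq^r$. Then $\mathcal D\circ\mathrm{cor}_r\equiv U_r\circ\mathcal D\pmod{p^n}$.
\item We have $a_1(\mathcal D(T_rz))=a_r(\mathcal Dz)$ for all $r\ge1$.
\item Let $H_\alpha^+$ be the $G_{L_\alpha}$-invariants of $H^1(Y_{\alpha,\overline L},\Z_p)$. Then $\mathcal D$ kills the image of $H^1(L_\alpha,H_\alpha^+\otimes\cO_L/p^n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $r$ is prime, so $\mu_r\subset L$. We have $\mathcal DV_r=rV_r\mathcal D$, and $V_r\,\mathrm{cor}_r$ is the sum of the substitutions $\qq\mapsto\zeta\qq$ over $\zeta\in\mu_r$. These commute with $\mathcal D$. Hence $rV_r\mathcal D\,\mathrm{cor}_r\equiv rV_rU_r\mathcal D$ modulo $p^{n+1}$, which gives the claim.

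(2) On the Tate curve, $T_rz$ is the sum of the terms $V_a\,\mathrm{cor}_{r/a}\langle a\rangle z$, over $a\mid r$ prime to $Mp$. Only $a=1$ contributes to $a_1$. Now use (1).

(3) On the Tate curve, this image is spanned by symbols $\{a,u\}$, where $a\in L_\alpha^\times$ and $u$ is a Kummer representative of some $\eta\in H^+_\alpha$ modulo $p^n$. So it suffices to show that $\vartheta u/u\equiv0\pmod{p^n}$. The maps $u\mapsto a_r(\vartheta u/u)$, taken modulo all powers of $p$, define a Galois-equivariant map $H^1(Y_{\alpha,\overline L},\Z_p(1))\to\C_p$. It kills $H_\alpha^+(1)$, because $\C_p(-1)$ has no invariants \cite[\S3.3]{Tat}.
\end{proof}

\subsection{A reciprocity congruence}
We need two facts from Hodge--Tate theory.

(HT1) Let $A$ be a formal $\cO_{\C_p}$-algebra that is \'etale over a two-dimensional torus with coordinates $T_1,T_2$. Consider the $A$-linear map
\[
\Omega^2_A/p^n\longrightarrow H^2(\mathrm{Spa}\,A[1/p],\widehat{\cO}^+/p^n)
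\]
sending $d\log T_1\wedge d\log T_2$ to the cup product $(T_1)\cup(T_2)$ of Kummer classes. Up to torsion killed by an absolute power of $p$, it is an isomorphism and sends $d\log u\wedge d\log u'$ to $(u)\cup(u')$ for all $u,u'\in A^\times$. In the limit its inverse is the Hodge--Tate map $H^2(\widehat\cO)\to\Omega^2$. See \cite{Fal88} and \cite[\S8]{BMS}.

(HT2) Combining this map with the Hodge--Tate map of the universal abelian surface gives the Eichler--Shimura map $\mathrm{ES}$, from $H^2(S'_{1,\C_p},\mathcal L)\otimes\C_p$ to forms of weight $l$. It commutes with Hecke correspondences, and its image contains the cuspforms. This is the Hilbert case of \cite{Fal87}. It follows from the surjectivity of the Hodge--Tate map onto the holomorphic forms of top degree on a smooth compactification of the Kuga--Sato variety \cite{Fal88}.

Let $\phi^p$ be a tame vector fixed by $V_1(M)$. Put $\breve g=g_{\phi^p\otimes\phi_p^{\rm ord}}$, where $\phi_p^{\rm ord}$ is the ordinary $p$-stabilized vector. The operator $W$ exchanges the tame eigensystem of $g$ with its complex conjugate. So by (HT2), after multiplying $\phi^p$ by a power of $p$, we can choose $\xi$ with $\mathrm{ES}(W^*\xi)=\breve g$.

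\begin{prop}\label{prop:rec}
There is a constant $n_0$ with the following property. For every $n$, every large enough $L$, and all $\alpha$ large enough in terms of $n$, $L$ and $b$,
\[
\mathcal D(z_{\alpha,b})\equiv pb\cdot U_p^\alpha\,\breve g(\qq,\zeta_\alpha^b)\pmod{p^{n-n_0}} .
\]
\end{prop}
\begin{proof}
By \cite{MS}, on a dense open subset of $S'_{n,L}$ we can write $W^*\tilde\xi_n=\sum_i\lambda_i\{u_i,u_i'\}$, with $\lambda_i\in\cO_L$ and rational functions $u_i,u_i'$. Each of these functions is a quotient of modular forms. So it is a constant times a quotient of two \emph{primitive} elements of $\mathcal R=\cO_L[\xx^{\pm1}][\![\qq]\!]$, meaning elements with nonzero reduction. Let $Q$ be the product of all these primitive elements, and define $\Omega\in Q^{-1}\mathcal R$ by
\[
\sum_i\lambda_i\,d\log u_i\wedge d\log u_i'=\Omega\;d\log\qq\wedge d\log\xx .
\]

We first compare $\Omega$ with $\breve g$. For $r\in|\C_p^\times|$ with $r<1$, Mumford's construction maps the torus $|\qq|=r$, $|\xx|=1$ to $S'_n$. Over this torus, the Hodge--Tate map on $\mathcal L$ is contraction with a generator of the toric part of the Tate module. Modulo $p^n$ that generator is the level structure. So contraction turns $W^*\xi$ into a class in $H^2(\widehat\cO^+)$ that lifts $W^*\xi_n$ and has Hodge--Tate image $\breve g\,d\log\qq\wedge d\log\xx$. (We absorb a fixed nonzero constant into ES.)

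Now pass to a dense open subset of the reduction of the torus, on which the symbol expression is valid and the $u_i,u_i'$ are constants times units. By (HT1), the Gauss norm of $\Omega-\breve g$ on the torus is at most $|p|^{n-n_1}$, with $n_1$ absolute. The same bound then holds for the power series $Q(\Omega-\breve g)$. Letting $r\to1$, we obtain the coefficientwise congruence
\begin{equation}\label{eq:cong}
Q\,(\Omega-\breve g)\equiv0\pmod{p^{n-n_1}} .
\end{equation}

If $u\in\mathcal R$ is primitive, the valuation of $u(\qq,\zeta_\alpha^b)\in\mathcal E$ tends to $0$ as $\alpha\to\infty$. So for large $\alpha$ we may pull back the symbol expression along $\xx\mapsto\zeta_\alpha^b$, and the chain rule gives
\[
\partial\log u(\qq,\zeta_\alpha^b)\equiv pb\cdot\Bigl(\frac{\xx}{u}\frac{du}{d\xx}\Bigr)(\qq,\zeta_\alpha^b)\pmod{p^n}.
\]
Moreover $\partial\log$ kills $L^\times$ modulo $p^n$. Hence $\mathcal D$ sends the pullback to $pb\,\Omega(\qq,\zeta_\alpha^b)$. By \eqref{eq:cong}, this is congruent to $pb\,\breve g(\qq,\zeta_\alpha^b)$ modulo $p^{n-n_1}$.

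Finally, $\mathrm p$ has degree $p^\alpha$ and is totally ramified over the cusp $\infty$, with parameter $\qq^{1/p^\alpha}$. On the Tate curve $\mathrm p_*$ is therefore $\mathrm{cor}_{p^\alpha}$, and we conclude by Lemma~\ref{lem:D}(1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}
We first choose the test vector. Twisting $\psi$ by the Legendre symbol modulo $p$, composed with the norm, multiplies $\varrho_\psi$ by that symbol and leaves the family $\hf$ unchanged. Since $b_1$ is a square and $b_2$ is not, one of these two characters, say $\psi^*$, satisfies
\begin{equation}\label{eq:nonzero}
C_1b_1\varrho_{\psi^*}(b_1)+C_2b_2\varrho_{\psi^*}(b_2)\ne0 .
\end{equation}
By Theorem~\ref{thm:occur}, some character in $\psi^*X_{\iota_p}$ occurs. By Lemma~\ref{lem:test}, applied one prime at a time, it is detected by a tame vector $\phi^p$ fixed by $V_1(M)$, for some power $M$ of $d_FN$. By Proposition~\ref{prop:one}, the series $\mathcal G$ attached to $\psi^*$ and $\phi^p$ has $\mathcal G_\hf\ne0$.

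Let $\breve g$ and $\xi$ be as above, and let $\mu$ be the measure on $\Z_p$ attached to $\breve g$ by \eqref{eq:measure}. The Kirillov function of $\phi_p^{\rm ord}$ equals $1$ on the set \eqref{eq:set}, and $e$ only sees coefficients with $p\mid n$. So $\mu(\varrho_{\psi^*\chi})=\mathcal G(\hat\chi)$ for $\chi\in X_{\iota_p}$, where characters of $\Z_p^\times$ are extended by zero.

Suppose that the theorem fails at level $M$. Let $\mathbb T$ be the ordinary Hecke algebra of tame level $M$. It acts through the transposed operators on $\mathbb H=\varprojlim e'H^1(Y_{\alpha,\overline\Q},\cO(1))$. Some nonzero $\Lambda$-multiple $\mathbf t\in\mathbb T$ of the idempotent of $\hf$ factors as $\mathbb H\to\V_\hf^{\oplus r}\to\mathbb H$, with Galois-equivariant maps, the first being given by test vectors.

Multiply $\mathbf t$ by $\mathbf t_0$ and by a common annihilator of the local classes attached to a basis of test vectors. The image of $\mathrm{Fil}^1\V_\hf$ at level $\alpha$ lies in $H_\alpha^+\otimes\cO(1)$, because inertia acts on $\mathrm{Fil}^1\V_\hf$ by the cyclotomic character times diamond operators. Undoing $\lambda_\alpha$ on $Y_\alpha$ turns the transposed operators into the usual ones. From \eqref{eq:two} and Lemma~\ref{lem:D}(3) we conclude that
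\begin{equation}\label{eq:kill}
\mathcal D(\mathbf t'\mathbf t\,z_\alpha)=0\quad\text{for all }\mathbf t'\in\mathbb T,\qquad z_\alpha=C_1z_{\alpha,b_1}+C_2z_{\alpha,b_2}.
\end{equation}
Here $n$ is arbitrary, $L$ and then $\alpha$ are large, and $\mathbf t$ does not depend on them.

As $\mathcal G_\hf\neq0$, there is $d\geq1$ with $a_d(\mathbf t\mathcal G)\ne0$. Take $\mathbf t'=T_dU_p^{-\alpha}$. By the duality between modular forms and Hecke algebras \cite[\S2]{Hid86}, $\mathbf t'\mathbf t$ acts on $M_2(\Gamma_1(Mp^\alpha))\oplus S_{2l}(\Gamma_1(Mp^{2\alpha}))$ as a finite sum $\sum c_rT_r$ with $c_r\in\cO$. It acts in the same way on $H^1(Y_{\alpha,\overline\Q},\cO)$, and so on $z_\alpha$. The forms $\breve g(\qq,\zeta_\alpha^b)$ lie in the second summand. Combining \eqref{eq:kill}, Lemma~\ref{lem:D}(2) and Proposition~\ref{prop:rec}, we obtain
\[
0=\sum_rc_r\,a_r(\mathcal Dz_\alpha)\equiv p\sum_{i=1,2}C_ib_i\,a_d\bigl(\mathbf t\,\breve g(\qq,\zeta_\alpha^{b_i})\bigr)=p\,\Xi(\zeta_\alpha)\pmod{p^{n-n_0}},
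\]
where
\[
\Xi(\xx)=\sum_{i=1,2}C_ib_i\int_{\Z_p}\xx^{b_im}\,d\mu'(m)\in\cO[\![\xx-1]\!][1/p],\qquad\mu'=a_d\circ\mathbf t\circ\mu .
\]
Since $n$ is arbitrary, $\Xi(\zeta_\alpha)\to0$. By Weierstrass preparation, the values of a nonzero power series at the $\zeta_\alpha$ have bounded valuation for large $\alpha$. Hence $\Xi=0$.

The measure corresponding to $\Xi$ is therefore zero. Integrating $\varrho_{\psi^*\chi}$ against it gives
\[
\Bigl(\sum_{i=1,2}C_ib_i\,\varrho_{\psi^*\chi}(b_i)\Bigr)\cdot a_d(\mathbf t\mathcal G)(\hat\chi)=0\qquad\text{for all }\chi\in X_{\iota_p}.
\]
Both factors are values of nonzero elements of $\Lambda[1/p]$, the first by \eqref{eq:nonzero}. This is a contradiction. \qed

\section{Applications}\label{sec:app}

We now prove Theorem~\ref{C}, with the level and test vectors of Theorem~\ref{thm:class}.

\subsection{Iwasawa Main Conjecture}
Theorem C of \cite{ACR25} states that the ranks and the divisibility in part (1) hold whenever $V_\psi$ has big image and $\kappa_{\psi,g,\infty}$ is not torsion. So part (1) follows from Theorem~\ref{thm:class}.

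For part (2) we work over $\mathrm{Frac}\,\Lambda$. The arithmetic specializations of $\V^\dag$ are pure of weight $-1$ at all primes other than $p$, by \cite{Bla}. Their local cohomology there vanishes, so the local conditions away from $p$ play no role.

At $p$, the balanced and unbalanced conditions come from the Lagrangian submodules $\mathscr F^2\V^\dag$ and $\V^f$. Their intersection has rank three and their sum has rank five. Let $\Sel_\cap\subset\Sel_+$ be the Selmer groups defined by the intersection and the sum. Every graded piece is twisted by an infinitely ramified character of the family, so its $H^0$ and $H^2$ vanish over $\mathrm{Frac}\,\Lambda$. The two local conditions are thus orthogonal complements, with a quotient of dimension two. Poitou--Tate duality gives $\dim\Sel_+/\Sel_\cap=1$.

By part (1), $\Sel_{\bal}$ is the line spanned by $\kappa_{\psi,g,\infty}$. By Theorem~\ref{thm:class}, this class is not in $\Sel_{\mathcal F}$. Hence $\Sel_\cap\subset\Sel_{\bal}\cap\Sel_{\mathcal F}=0$, and so $\Sel_+=\Sel_{\bal}$. Since $\Sel_{\mathcal F}\subset\Sel_+$, we get $\Sel_{\mathcal F}=0$. The unbalanced condition is self-dual, so $X_{\mathcal F}(\K[p^\infty],A)$ has rank zero.

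\subsection{Bloch--Kato conjecture}
The Selmer complexes defined by $\mathscr F^2\V^\dag$ and $\V^f$ are perfect over $\Lambda$ and commute with specialization. So for all but finitely many $\psi'\in\psi X_{\iota_p}$, the balanced Selmer group of $V_{\psi'}$ is the line spanned by the specialization of $\kappa_{\psi,g,\infty}$, and the unbalanced one is zero.

The subrepresentation carrying the positive Hodge--Tate weights is the specialization of $\mathscr F^2\V^\dag$ if $2\le k'<2l$, and that of $\V^f$ if $k'\ge2l$. Discard the finitely many $\psi'$ for which a graded piece has nonzero $H^0$ or $H^2$. For the others, the local condition defined by this subrepresentation is that of Bloch--Kato. Together with Theorem~\ref{B}, this proves part (3). \qed

\end{document}
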